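\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{con}[thm]{Conjecture}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title{Five-cycle double covers and prescribed cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Can a given circuit of a bridgeless graph be completed to a cycle double cover, and how many cycles does this take? We prove that every circuit is a subgraph of a member of a double cover by five cycles. This settles the Strong Cycle Double Cover Conjecture and the $5$-Cycle Double Cover Conjecture. We deduce that every non-separating cycle with at most three components is a member of a double cover by six cycles, and six is best possible. Hoffmann-Ostenhof, Zhang and Zhang had shown this when the remaining edges form a tree.
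\end{abstract}

\section{Introduction and definitions}

Graphs are finite and may have loops and parallel edges. A \emph{circuit} is a connected $2$-regular graph. A \emph{cycle} is a subgraph with all degrees even. We identify a cycle with its edge set, so it has no isolated vertices, and it may be empty. A cycle $C$ of $G$ is \emph{non-separating} if $G-E(C)$ is connected. A \emph{$k$-CDC} of $G$ is a list of $k$ cycles, its \emph{members}, which together cover each edge exactly twice. A \emph{cycle double cover (CDC)} is a $k$-CDC for some $k$.

The conjecture of Szekeres and Seymour that all bridgeless graphs have a CDC was proved in 2026 by OpenAI \cite{OAI}; see also \cite{Oum}. That proof gives an $8$-CDC and does not allow a circuit to be prescribed. Two classical strengthenings remained open. The Strong-CDCC asks for a CDC having a given circuit as a member (see \cite{Z2}). The $5$-CDCC of Celmins and Preissmann asks for a $5$-CDC (see \cite{Z2,HS}). Hoffmann-Ostenhof combined them as follows.

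\begin{con}[Strong $5$-CDCC \cite{HO}]\label{con:strong}
Every circuit of a bridgeless cubic graph $G$ is a subgraph of a member of a $5$-CDC of $G$.
\end{con}

The closest earlier result known to us is due to Ulyanov \cite{U}, who proved Sabidussi's compatibility conjecture and with it Conjecture \ref{con:strong} for dominating circuits. For $5$-CDCs of special classes of graphs, see \cite{LHLZ} and the references there.

A disconnected cycle cannot always be prescribed, as a $2$-factor of the Petersen graph shows. Hoffmann-Ostenhof proposed a sufficient condition.

\begin{con}[see \cite{HZZ}]\label{con:nonsep}
Every non-separating cycle of a bridgeless cubic graph $G$ is a member of a CDC of $G$.
\end{con}

The main theorem of Hoffmann-Ostenhof, Zhang and Zhang \cite{HZZ} states that a cycle $C$ of a $2$-edge connected graph is a member of a $6$-CDC if $C$ has at most three components and the other edges form a tree. They also show that five cycles suffice there, apart from graphs contractible to the Petersen graph when $C$ has three components.

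Our main result, Theorem \ref{t:strong}, proves Conjecture \ref{con:strong} for all bridgeless graphs and all connected cycles. Theorem \ref{t:nonsep} then removes the tree hypothesis from the $6$-CDC theorem of \cite{HZZ}. It also allows any number of components, provided that among any four of them two are separated by an edge-cut of size at most three avoiding $C$. We do not prove Conjecture \ref{con:nonsep} in full. Section \ref{s:cor} contains consequences for cubic graphs, and Section \ref{s:open} discusses sharpness and the case left open.

To prove Theorem \ref{t:strong} we enlarge the given circuit to a $2$-regular subgraph $F$, one circuit at a time, until contracting $F$ leaves a graph with a nowhere-zero $4$-flow. The growth is modelled on Seymour's proof of the $6$-flow theorem \cite{S6}, and it uses Catlin's reduction as in \cite{HZZ}. Each new circuit is chosen so that it does not separate the edges leading back to the part already treated (Proposition \ref{p:circuit}). This keeps $F$ \emph{tame}, which is the condition under which Ulyanov's parity lemma turns the flow into a $5$-CDC. The theorem of \cite{OAI} is not used.

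For $X\subseteq V(G)$, let $\delta(X)$ be the set of edges leaving $X$, and let $d(X)=|\delta(X)|$. We write $G/F$ for $G/E(F)$; chords of the circuits of $F$ become loops. Flows take values in the field $\F_4$, so no orientation is needed. By a theorem of Tutte, nowhere-zero $\F_4$-flows exist exactly when nowhere-zero $4$-flows do.

\section{Preliminary lemmas}

We quote three results.

\begin{lemma}[Goddyn, Zhang; see {\cite[Lemma 3.5.6]{Z1}}]\label{l:4cdc}
If $G$ has a nowhere-zero $4$-flow, then every cycle of $G$ is a member of a $4$-CDC.
\end{lemma}

\begin{lemma}[Catlin \cite{Cat}]\label{l:catlin}
If $Z$ is a circuit of $G$ of length at most four and $G/Z$ has a nowhere-zero $4$-flow, then $G$ has one too.
\end{lemma}

\begin{lemma}[Seymour \cite{S2}, Thomassen \cite{T2}; see {\cite[(2.4)]{RST}}]\label{l:two}
Let $a,b,c,t$ be distinct vertices of a simple graph $J$. Suppose that every set $W\subseteq V(J)-\{a,b,c,t\}$ with $|W|\ge2$ has at least four neighbours outside $W$. Then $J$ is planar, or it contains an $a$--$b$ path and a $t$--$c$ path which are vertex-disjoint.
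\end{lemma}

Define $q:\F_4\to\F_2$ by $q(z)=z^3$, so that $q(z)=1$ if and only if $z\neq0$. Then $\ip yz=q(y+z)+q(y)+q(z)$ is a non-degenerate alternating $\F_2$-bilinear form. The next lemma is Ulyanov's. He proves it with the Chevalley--Warning theorem, and we include a short proof by Pfaffians.

\begin{lemma}[{\cite[Lemma 5.1]{U}}]\label{l:parity}
For distinct $i,j\in\{1,\dots,m\}$ let $\beta_{ij}:\F_4\times\F_4\to\F_2$ be $\F_2$-bilinear, with $\beta_{ij}(y,z)=\beta_{ji}(z,y)$. Then there are non-zero $x_1,\dots,x_m\in\F_4$ such that $\sum_{j\ne i}\beta_{ij}(x_i,x_j)=0$ for every $i$.
\end{lemma}

\begin{proof}
For $\lambda\in\F_2^m$ consider the alternating form
\[
B_\lambda(y,x)=\sum_{i\neq j}\beta_{ij}(y_i,x_j)+\sum_i\lambda_i\ip{y_i}{x_i}
\]
on $\F_4^m\cong\F_2^{2m}$. Its Pfaffian is multilinear in $\lambda$, and the coefficient of $\lambda_1\cdots\lambda_m$ is $1$. Hence $B_\lambda$ is non-degenerate for an odd number of $\lambda$. So the number of pairs $(\lambda,x)$ with $x$ in the radical of $B_\lambda$ is odd. The pairs in which some $x_i$ is zero can be matched up by changing $\lambda_i$ for the least such $i$. Thus some pair has all $x_i\ne0$. Now evaluate $B_\lambda(y,x)=0$ at the vector $y$ with $y_i=x_i$ and all other entries zero.
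\end{proof}

The following lemma, proved by uncrossing cuts, will exclude circuits which come close to only one terminal.

\begin{lemma}\label{l:pack}
Let $\Gamma$ be a loopless graph with a set $S$ of vertices, called nodes, such that all other vertices have degree at most three. Put $\lambda_x=\deg_\Gamma(x)$ for $x\in S$, and suppose that
\begin{equation}\label{e:cut}
d(X)\ge\lambda_x\quad\text{whenever } X\cap S=\{x\}.
\end{equation}
Then $\Gamma$ has a spanning subgraph $\Gamma'$ containing all edges at the nodes, such that no vertex outside $S$ has degree one in $\Gamma'$ and every circuit of $\Gamma'$ contains at least two nodes.
\end{lemma}

\begin{proof}
By Menger's theorem, \eqref{e:cut} says that each node $x$ is joined to $S-x$ by $\lambda_x$ edge-disjoint paths. Let $\Gamma'$ be an edge-minimal spanning subgraph satisfying \eqref{e:cut} with the same numbers $\lambda_x$. It contains all edges at the nodes and has no vertex of degree one outside $S$. We work in $\Gamma'$ from now on. Call $X$ \emph{$x$-tight} if $X\cap S=\{x\}$ and $d(X)=\lambda_x$. By minimality every edge leaves some tight set. By submodularity a union of $x$-tight sets is $x$-tight.

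Let $X$ be $x$-tight, and take $\lambda_x$ edge-disjoint paths from $x$ to $S-x$. Each uses exactly one edge of $\delta(X)$. Call its initial part, up to and including this edge, a \emph{leg}. Every edge of $\delta(X)$ lies on a leg. Inside $X$ two legs share only $x$, because the other vertices of $X$ have degree at most three. A path from another node which enters $X$ can be redirected, from the edge where it first enters, along a leg to $x$, and this preserves edge-disjointness. So by minimality every edge inside $X$ lies on a leg. Consequently $\Gamma'[X]$ is a forest, and every circuit using an edge of $\delta(X)$ passes through $x$.

Suppose that a circuit $Z$ contains at most one node. By the above it contains exactly one, say $x$, and each of its edges leaves an $x$-tight set. Let $X$ be the union of all $x$-tight sets. Then each edge of $Z$ has an end in $X$. A vertex $w\in V(Z)-X$ would have two edges to $X$, giving $d(X\cup\{w\})<\lambda_x$. Hence $Z$ lies in the forest $\Gamma'[X]$, a contradiction.
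\end{proof}

We end this section with two standard operations.

\medskip\noindent\textbf{Expansion.}
Let $C$ be a cycle of a connected bridgeless graph $G$ with at least one edge, and fix an Euler tour of each component of $C$. Replace each vertex $v$ by a new circuit $O_v$. Attach each end at $v$ of an edge outside $C$ to a vertex of $O_v$. For each passage of a tour through $v$, take a new edge $pp'$, attach the arriving edge to $p$ and the departing edge to $p'$, and join $p$ and $p'$ to $O_v$. Choose the length of $O_v$ so that each of its vertices is used exactly once.

The resulting graph $G^\circ$ is cubic, connected and bridgeless. The tours become disjoint circuits, whose union $C^\circ$ is non-separating if $C$ is. Edge-cuts of $G$ avoiding $C$ are edge-cuts of $G^\circ$ avoiding $C^\circ$. Contracting the new edges turns a $k$-CDC of $G^\circ$ into a $k$-CDC of $G$, and $C^\circ$ into $C$.

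\medskip\noindent\textbf{Splitting along a small cut.}
We regard a $k$-CDC as a labelling of the edges by pairs of \emph{colours} from $\{1,\dots,k\}$, such that each colour occurs an even number of times at each vertex. We write $ab$ for $\{a,b\}$. Let $G$ be a connected bridgeless cubic graph, and consider an edge-cut of size two or three with at least two vertices on each side. Both sides are connected. Contract one side, and suppress the new vertex if it has degree two. Doing this for either side gives two smaller bridgeless cubic graphs $G_1,G_2$. In a $k$-CDC of $G_i$ the labels on the cut have the form $ab,ab$ or $ab,bc,ca$. So $k$-CDCs of $G_1$ and $G_2$ combine to one of $G$ after permuting the colours in $G_2$. A colour which appears on the cut in neither cover can be left fixed.

\section{Main results}

\subsection*{Tame subgraphs}

Let $G$ be a loopless cubic graph and $K\subseteq V(G)$. Form $G_K$ by identifying all vertices outside $K$ to one vertex $r$ and deleting the loops at $r$. If $K=V(G)$, then $G_K=G$. Given a flow $f$ of a graph, call an edge set $A$ \emph{$f$-closed} if the function which equals $f$ on $A$ and zero elsewhere is again a flow.

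\begin{definition}
A possibly empty $2$-regular subgraph $F$ of $G[K]$ is \emph{tame in $K$} if $E(G_K/F)$ has a partition into \emph{classes} such that $\delta(K)$ lies in a single class and, for every nowhere-zero flow $f$ of $G_K/F$, the $f$-closed sets are exactly the unions of classes.
\end{definition}

Note that the partition must not depend on $f$. Note also that the flow condition at $r$ follows from the conditions at the other vertices.

\begin{lemma}\label{l:tame}
\begin{enumerate}
\item[(1)] The empty subgraph is tame in a single vertex.
\item[(2)] Let $G[K]$ be connected, let $K_1,\dots,K_s$ partition $K$, and let $F_i$ be tame in $K_i$. Then $\bigcup F_i$ is tame in $K$.
\item[(3)] Let $D$ be a circuit of $G[K]$, let $K_1,\dots,K_s$ be the vertex sets of the components of $G[K]-V(D)$, and let $F_i$ be tame in $K_i$. Suppose that $\delta(K)=\emptyset$, or that $s\geq1$ and every edge of $\delta(K)$ has an end in $K_1$, except possibly for one edge $a$ with an end on $D$. Then $D\cup\bigcup F_i$ is tame in $K$.
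\end{enumerate}
\end{lemma}

\begin{proof}
(1) The three values at the vertex are non-zero and sum to zero, so no one or two of them sum to zero.

In (2) and (3) let $F$ be the union in question and $f$ a nowhere-zero flow of $G_K/F$. It restricts to a nowhere-zero flow of each $G_{K_i}/F_i$. Thus an edge set $A$ satisfies the conditions for closedness inside $K_i$ if and only if it splits no class of $K_i$.

(2) There are no further conditions, so the classes of $K$ arise by merging intersecting classes of the $K_i$. Since $G[K]$ is connected, all the sets $\delta(K_i)$ end up in one class.

(3) Suppose that $A$ splits no class of any $K_i$. Only the condition at the contracted circuit $D$ remains. Chords of $D$ contribute nothing to it. Neither does a set $K_i$ with all edges of $\delta(K_i)$ going to $D$, because $f$ sums to zero on $\delta(K_i)$. By the flow condition at $D$, the sum of $f$ over the edges between $K_1$ and $D$ is $f(a)\ne0$ if $a$ exists, and zero otherwise. So the remaining condition is void if $a$ does not exist. Otherwise it says that $a\in A$ if and only if $\delta(K_1)\subseteq A$. Hence we may take the classes of the $K_i$, with $a$ added to the class containing $\delta(K_1)$, and one singleton class for each chord.
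\end{proof}

The next proposition extends Ulyanov's computation for dominating circuits. Its last step is the exchange used in \cite{HO} and in \cite[Theorem 3.1]{HZZ}.

\begin{prop}\label{p:cover}
Let $G$ be a loopless cubic graph. If $F$ is tame in $V(G)$ and $G/F$ has a nowhere-zero $4$-flow, then $F$ is a member of a $5$-CDC of $G$.
\end{prop}

\begin{proof}
Let $f$ be a nowhere-zero flow of $G/F$, and let $A_1,\dots,A_m$ be the classes. As $A_i$ is $f$-closed, $G$ has a flow $\varphi_i$ which equals $f$ on $A_i$ and vanishes outside $A_i\cup E(F)$. For $v\in V(F)$ let $e_v,e_v'$ be the edges of $F$ at $v$, and let $g_v$ be the third edge. For a flow $\psi$ of $G$ put
\begin{equation}\label{e:s}
s_\psi(v)=q(\psi(e_v))+q(\psi(e'_v))=q(\psi(g_v))+\ip{\psi(g_v)}{\psi(e_v)} .
\end{equation}
Let $V_i=\{v\in V(F):g_v\in A_i\}$, and for $i\ne j$ define
\[
\beta_{ij}(y,z)=\sum_{v\in V_i}\ip{y\varphi_i(g_v)}{z\varphi_j(e_v)}.
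\]
For $\psi=y\varphi_i$ and $\chi=z\varphi_j$ the supports are disjoint outside $F$. Counting each edge of $F$ from both ends therefore gives
\begin{align*}
0&=\sum_{v\in V(F)}\bigl(\ip{\psi(e_v)}{\chi(e_v)}+\ip{\psi(e'_v)}{\chi(e'_v)}\bigr)\\
&=\sum_{v\in V(F)}\bigl(\ip{\psi(g_v)}{\chi(e_v)}+\ip{\psi(e_v)}{\chi(g_v)}\bigr)=\beta_{ij}(y,z)+\beta_{ji}(z,y).
\end{align*}
Choose $x_1,\dots,x_m$ by Lemma \ref{l:parity} and put $\varphi=\sum x_i\varphi_i$. This flow is non-zero outside $F$. The function $s_{x_i\varphi_i}$ vanishes outside $V_i$, and its sum over $V(F)$ is zero because each edge of $F$ is counted twice. Hence, by \eqref{e:s},
\begin{equation}\label{e:class}
\sum_{v\in V_i}s_\varphi(v)=\sum_{v\in V_i}s_{x_i\varphi_i}(v)+\sum_{j\ne i}\beta_{ij}(x_i,x_j)=0\qquad(1\le i\le m).
\end{equation}

Call the components of $G-E(F)$ \emph{pieces}. For a piece $P$ and a circuit $Z$ of $F$ put
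\[
\sigma(P)=\sum_{v\in V(P)\cap V(F)}s_\varphi(v),\qquad b_Z(P)=\sum_{v\in V(P)\cap V(Z)}\varphi(g_v).
\]
Adding a constant $c_Z\in\F_4$ to $\varphi$ along each circuit $Z$ changes $\sigma(P)$ by $\sum_Z\ip{b_Z(P)}{c_Z}$. We claim that the $\F_2$-linear system
\[
\sum_Z\ip{b_Z(P)}{c_Z}=\sigma(P)\qquad\text{for all pieces }P
\]
has a solution. Suppose that the left sides sum to zero identically over a set $\mathcal P$ of pieces. Then $\sum_{P\in\mathcal P}b_Z(P)=0$ for every $Z$. So the edges of these pieces form a closed set for the nowhere-zero flow which $\varphi$ induces on $G/F$. By tameness this set is a union of classes, and \eqref{e:class} gives $\sum_{P\in\mathcal P}\sigma(P)=0$. This proves the claim.

We may thus assume that $\sigma(P)=0$ for all $P$. Let $M\subseteq E(F)$ be the set of edges on which $\varphi$ vanishes. It is a matching, and $s_\varphi(v)=1$ exactly at the ends of its edges. So each piece contains an even number of these ends. Being connected, it has a subgraph whose vertices of odd degree are exactly these ends. Together with $M$ these subgraphs form a cycle $J$ with $E(J)\cap E(F)=M$. By Lemma \ref{l:4cdc}, $G-M$ has a $4$-CDC with $J\sd F$ as a member. Replacing this member by $J$ and $F$ gives a $5$-CDC of $G$.
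\end{proof}

\subsection*{Choosing the next circuit}

\begin{definition}
A vertex set $U$ of a loopless cubic graph $G$ is \emph{reduced} if
\begin{enumerate}
\item[(R1)] $d(X)\ge4$ for all $X\subseteq U$ with $|X|\ge2$, and
\item[(R2)] $G[U]$ has no circuit of length at most five.
\end{enumerate}
\end{definition}

Recall that in a $2$-edge connected graph of maximum degree three, any two vertices or edges lie on a common circuit.

\begin{lemma}\label{l:link}
Let $U$ be reduced and let $X\subseteq U$ satisfy $d(X)=4$. Let $t\in X$ have one neighbour outside $X$ and two neighbours $t',t''$ in $X$. Suppose that $d(X')\ge5$ for every proper subset $X'$ of $X$ containing $t,t',t''$. Then $G[X]$ is $2$-edge connected, so the edges of $\delta(X)$ have four distinct ends in $X$. If these are named $t,a,b,c$, with $a,b,c$ in any order, then $G[X]$ contains an $a$--$b$ path through $t'$ or $t''$ and a $t$--$c$ path disjoint from it.
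\end{lemma}

\begin{proof}
If $X$ splits into non-empty sets $X_1,X_2$ with at most one edge between them, then $d(X_1)+d(X_2)\le6$. By (R1) both are singletons, although $|X|\ge3$. So $G[X]$ is $2$-edge connected.

The graph $G[X]$ has $(3|X|-4)/2$ edges. A $2$-connected planar graph of girth at least six on $n$ vertices has at most $(3n-6)/2$ edges, so $G[X]$ is not planar. Suppose that $W\subseteq X-\{a,b,c,t\}$ has at least two vertices and at most three neighbours outside $W$. Adding to $W$ the neighbours which have two or more edges to $W$ gives a set with $d\le3$, contrary to (R1). By Lemma \ref{l:two}, $G[X]$ contains disjoint $a$--$b$ and $t$--$c$ paths.

Add a new edge $ab$ to $G[X]$. Choose a $2$-edge connected subgraph $Y$ containing the new edge such that $t$ and $c$ lie in one component $Q$ of $G[X]-V(Y)$, with $|V(Y)|$ maximum. It suffices to show that $t'$ or $t''$ lies in $Y$, for then $Y$ has a circuit through this vertex and the new edge. Suppose instead that $t',t''\in V(Q)$.

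An \emph{ear} is a path of $Q$, possibly a single vertex, whose ends are joined to $Y$ by two distinct edges. By the choice of $Y$, every ear meets every $t$--$c$ path of $Q$. Let $B$ be the component containing $t$ after all bridges of $Q$ are deleted. Each bridge of $Q$ incident with $B$ cuts off a connected subgraph $R$ disjoint from $B$. If $c\notin V(R)$, then all edges leaving $R$ other than the bridge go to $Y$. There are at least two of them, since $d(V(R))\ge3$. So $R$ contains an ear avoided by the $t$--$c$ paths, which is impossible.

Hence no bridge of $Q$ is incident with $B$ if $c\in V(B)$, and exactly one is otherwise. Put $w=c$ in the first case, and let $w$ be the end of this bridge in $B$ in the second. Since $t$ has degree two in $Q$, the graph $B$ is non-trivial and contains $t,t',t''$. It does not contain $a$, so $d(V(B))\ge5$. Each vertex of $B$ is incident with at most one edge leaving $B$. Therefore $w\ne t$, and three vertices $g_1,g_2,g_3\in V(B)-\{t,w\}$ have edges to $Y$.

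Take a circuit of $B$ through $t$ and $w$, and let $P_1,P_2$ be its two $t$--$w$ paths. Join each $g_i$ to this circuit by a shortest path in $B$. As $t$ and $w$ have degree two in $B$, each of these paths ends in the interior of $P_1$ or of $P_2$. Two of them end in the same one, say $P_1$. Then $B-V(P_2)$ contains an ear, while $P_2$ extends to a $t$--$c$ path of $Q$ avoiding it. This is a contradiction.
\end{proof}

In the next proof, the device of maximizing a component outside a circuit goes back to Tutte and to Thomassen and Toft \cite{TT}.

\begin{prop}\label{p:circuit}
Let $U$ be reduced, and let $K\subseteq U$ induce a connected graph of minimum degree at least two. Let $T$ be the set of vertices of degree two in $G[K]$, called terminals. Suppose that any two terminals have distance at least three in $G[K]$. Then $G[K]$ has a circuit $D$ such that
\begin{enumerate}
\item[(1)] $D$ contains at most one terminal,
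\item[(2)] at least two terminals have a neighbour on $D$, and
\item[(3)] $T-V(D)$ lies in one component of $G[K]-V(D)$.
\end{enumerate}
\end{prop}

\begin{proof}
By (R1), $|T|=d(K)\ge4$. For $t\in T$ let $t',t''$ be its neighbours in $K$, and put $N_t=\{t,t',t''\}$. These sets are pairwise disjoint, and $t',t''$ are not adjacent. For $X\subseteq K$ let $\partial(X)$ be the number of edges between $X$ and $K-X$. Call $X$ a \emph{$t$-set} if it contains $N_t$ and is disjoint from $N_u$ for all $u\in T-t$. Let $\lambda_t$ be the minimum of $\partial$ over all $t$-sets. A $t$-set satisfies $\partial(X)=d(X)-1\ge3$, and $\partial(N_t)=4$. So $T$ is the union of $T_3=\{t:\lambda_t=3\}$ and $T_4=\{t:\lambda_t=4\}$.

Let $X_t$ be an inclusion-minimal $t$-set with $\partial(X_t)=\lambda_t$. For $t\in T_4$ we have $X_t=N_t$, and for $t\in T_3$ Lemma \ref{l:link} applies to $X_t$. If $t\neq u$, then $X_t-X_u$ is a $t$-set, $X_u-X_t$ is a $u$-set, and
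\[
\partial(X_t-X_u)+\partial(X_u-X_t)\le\partial(X_t)+\partial(X_u).
\]
So minimality forces $X_t\cap X_u=\emptyset$.

Contract each $X_t$ in $G[K]$ to a node $x_t$, deleting the edges inside it. The resulting graph $\Gamma$ satisfies \eqref{e:cut}. Let $\Gamma'$ be given by Lemma \ref{l:pack}. Let $\widetilde K$ arise from $G[K]$ by contracting only the sets $X_t$ with $t\in T_3$. It is connected and has maximum degree three. Let $L$ be the subgraph of $\widetilde K$ formed by the edges of $\Gamma'$ and their ends. Then $L$ has minimum degree at least two and is disjoint from $T_4$. It contains $t'$ and $t''$ for each $t\in T_4$, and it contains $x_t$ with all three of its edges for each $t\in T_3$.

Choose a circuit $Z$ of $L$ and a component $M$ of $\widetilde K-V(Z)$ with as many vertices as possible. Such a pair exists. This is clear if $T_4\ne\emptyset$. Otherwise a shortest circuit of $L$ cannot span $\widetilde K$, as it would have a chord in $L$ at each of the at least four vertices $x_t$. Let $v$ be a vertex of $Z$ with a neighbour in $M$.

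We claim that $L-V(M)=Z$. The graph $L-V(M)-v$ is a forest, since any circuit in it would contradict the choice of $M$. A vertex of $L$ outside $M$ and $Z$ has no neighbour in $M$ and is not adjacent to $v$, so it has degree at least two in this forest. Hence only the ends of the path $Z-v$ can have degree at most one in the forest. It follows that the forest is this path, and the claim holds. We draw two conclusions.
\begin{itemize}
\item For $t\in T_3$, either $x_t$ lies in $M$, or it lies on $Z$ and its third edge goes to $M$.
\item For $t\in T_4$, either $t$ lies in $M$, or $t'$ and $t''$ both lie on $Z-v$.
\end{itemize}

If $T_4\subseteq V(M)$, put $\widetilde D=Z$ and $M'=V(M)$. Otherwise choose $u\in T_4-V(M)$ such that the subpath $P$ of $Z-v$ between $u'$ and $u''$ is as short as possible. Let $\widetilde D$ be the circuit formed by $P$ and $u$, and put
\[
M'=V(M)\cup\bigl(V(Z)-V(P)\bigr)\cup(T_4-u).
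\]
Here $Z-V(P)$ is a path containing $v$, and by the choice of $u$ every other vertex of $T_4-V(M)$ has a neighbour on it. So in both cases $M'$ is connected and disjoint from $\widetilde D$, and it contains every vertex of $T_4$ and every $x_t$ with $t\in T_3$ which is not on $\widetilde D$.

Now undo the contractions. If $t\in T_3$ and $x_t$ lies on $\widetilde D$, let $a,b\in X_t$ be the ends of its two edges in $\widetilde D$, and let $c\in X_t$ be the end of its edge to $M$. Replace $x_t$ by the $a$--$b$ path of Lemma \ref{l:link}. This path contains a neighbour of $t$, and the $t$--$c$ path joins $t$ to $M$. The resulting circuit $D$ satisfies (1) and (3), since all graphs $G[X_t]$ are connected. Finally, the edges of $\widetilde D$ in $\Gamma$ form a non-empty cycle of $\Gamma'$, which passes through two distinct nodes $x_s,x_t$. Both $s$ and $t$ then have a neighbour on $D$, which proves (2).
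\end{proof}

\begin{prop}\label{p:grow}
Let $U$ be reduced, and let $K\subseteq U$ be non-empty with $G[K]$ connected. Then there is a subgraph $F$, tame in $K$, such that $G_K/F$ has a nowhere-zero $4$-flow.
\end{prop}

\begin{proof}
We use induction on $|K|$. First we choose $D$, which is empty or a circuit of $G[K]$, and a circuit $Z$ of $G_K/D$ of length at most four. The circuit $Z$ will pass through $r$, and through the contracted vertex $v_D$ if $D$ is not empty.

If $G_K$ has a circuit of length at most four through $r$, take it as $Z$ and let $D$ be empty. Otherwise each vertex of $K$ has at most one edge to $r$, and any two vertices with such an edge have distance at least three in $G[K]$. Take $D$ from Proposition \ref{p:circuit}. If $D$ contains a terminal, then another terminal $t$ has a neighbour on $D$, and we let $Z=r\,v_D\,t\,r$. If it does not, two terminals $s,t$ have neighbours on $D$, and we let $Z=r\,s\,v_D\,t\,r$.

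Let $W$ be the set of vertices of $K-V(D)$ on $Z$. Let $K_1,\dots,K_n$ be the vertex sets of the components of $G[K]-V(D)-W$. Choose $F_i$ in $K_i$ by induction, and put $F=D\cup\bigcup F_i$. Apart from loops, $(G_K/F)/Z$ consists of the graphs $G_{K_i}/F_i$ glued at one vertex. So it has a nowhere-zero $4$-flow, and by Lemma \ref{l:catlin} so does $G_K/F$.

Each component of $G[K]-V(D)$ is partitioned into some of the $K_i$ and single vertices of $W$. By Lemma \ref{l:tame}(1) and (2), the union of the $F_i$ inside this component is tame in it. If $D$ is empty we are done. Otherwise parts (1) and (3) of Proposition \ref{p:circuit} allow us to apply Lemma \ref{l:tame}(3), and $F$ is tame in $K$.
\end{proof}

\subsection*{Connected cycles}

Short circuits are known to be reducible for the $5$-CDCC; see Huck \cite{Huck}. We need a version which preserves a prescribed circuit.

\begin{lemma}\label{l:min}
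Suppose that $G$ is a counterexample to Conjecture \ref{con:strong} with fewest vertices, and that the conjecture fails for its circuit $C$. Then $U=V(G)-V(C)$ is reduced.
\end{lemma}

\begin{proof}
Clearly $G$ is connected. If $X\subseteq U$ violates (R1), split along $\delta(X)$. One of the two smaller graphs contains $C$ and has a $5$-CDC as required, and the other has a $5$-CDC. They combine to a $5$-CDC of $G$ with $C$ inside a member. So (R1) holds.

Suppose that $Z=v_1\dots v_k$ is a shortest circuit of $G[U]$ and that $k\le5$. It has no chord, and $k\geq4$ by (R1). Let $e_i$ be the edge leaving $Z$ at $v_i$. Delete the edges $v_kv_1$ and $v_2v_3$. The remaining graph is $2$-edge connected. Otherwise some edge-cut of $G$ consists of deleted edges and at most one more edge. This cut meets $Z$, hence in exactly two edges, and so it avoids $C$. By (R1) its side not containing $C$ is a single vertex. That vertex would be incident with both deleted edges, which is impossible.

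Suppress the four vertices of degree two and use minimality. We obtain a labelling of the remaining graph by pairs from $\{1,\dots,5\}$ in which all labels on $C$ contain some colour $\gamma$. Give the deleted edges the empty label. If a pair $x$ meets each non-empty label on $Z$ in exactly one colour, then taking the symmetric difference of all labels on $Z$ with $x$ gives the required $5$-CDC of $G$.

If $k=4$, there are at most two such labels, and $x$ exists. Let $k=5$. We may assume that $v_3v_4$ and $v_4v_5$ have labels $12$ and $13$. Then $x=14$ or $x=15$ works, unless $v_1v_2$ has label $23$. In that case $e_1,\dots,e_5$ have labels
\[
(23,23,12,23,13).
\]
This sequence is invariant under exchanging $4$ and $5$, and also under exchanging $2$ and $3$ while reflecting $Z$ about $v_4$. So we may assume that $\gamma\notin\{2,4\}$.

Discard the labels on $Z$. Let $y,z$ be colours different from $\gamma$, with exactly one of them on $e_1$. The edges of $G-E(Z)$ carrying exactly one of $y,z$ form a subgraph with degree zero or two at each vertex outside $Z$. So they contain a path from $v_1$ to some other $v_j$. A \emph{$yz$-switch} exchanges $y$ and $z$ along this path. It preserves the parity conditions outside $Z$ and leaves $\gamma$ untouched.

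Perform a $24$-switch. If its path ends at $v_2$ or $v_3$, label $Z$ as in the first two rows of the table. Otherwise it ends at $v_4$, and the labels become $(34,23,12,34,13)$. Now perform a $14$-switch if $\gamma\in\{3,5\}$, and a $35$-switch if $\gamma=1$. The other six rows cover all outcomes.
\[
\begin{array}{c|c|c|c}
\text{switch}&\text{end}&e_1,\dots,e_5&v_1v_2,\ v_2v_3,\ v_3v_4,\ v_4v_5,\ v_5v_1\\\hline
24&v_2&34,34,12,23,13&13,14,24,34,14\\
24&v_3&34,23,14,23,13&13,12,24,34,14\\\hline
14&v_3&13,23,24,34,13&35,25,45,35,15\\
14&v_4&13,23,12,13,13&35,25,15,35,15\\
14&v_5&13,23,12,34,34&34,24,14,13,14\\\hline
35&v_2&45,25,12,34,13&35,23,13,14,34\\
35&v_4&45,23,12,45,13&35,25,15,14,34\\
35&v_5&45,23,12,34,15&34,24,14,13,35
\end{array}
\]
In each row we get a $5$-CDC of $G$ with $C$ inside the member $\gamma$. This contradiction proves (R2).
\end{proof}

\begin{thm}\label{t:strong}
Every bridgeless graph $G$ has a $5$-CDC. Moreover, every connected cycle of $G$ is a subgraph of a member of some $5$-CDC of $G$.
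\end{thm}

\begin{proof}
By expansion it suffices to prove Conjecture \ref{con:strong}. Take $G$ and $C$ as in Lemma \ref{l:min}, and let $K_1,\dots,K_s$ be the vertex sets of the components of $G-V(C)$. Choose $F_i$ in $K_i$ by Proposition \ref{p:grow}, and put $F=C\cup\bigcup F_i$. By Lemma \ref{l:tame}(3), $F$ is tame in $V(G)$. Apart from loops, $G/F$ consists of the graphs $G_{K_i}/F_i$ glued at one vertex, so it has a nowhere-zero $4$-flow. By Proposition \ref{p:cover}, $F$ is a member of a $5$-CDC. As $C\subseteq F$, this is a contradiction.
\end{proof}

\begin{cor}\label{c:span}
Let $C$ be a cycle of a bridgeless graph $G$. If some connected cycle $C^*$ contains all vertices of $C$, then $C$ is a member of a $6$-CDC of $G$. In particular this holds when $C$ is a circuit, so the Strong-CDCC is true.
\end{cor}

\begin{proof}
The edges of $A=E(C)-E(C^*)$ are loops in $G/C^*$, so $G-A$ is bridgeless. By Theorem \ref{t:strong} it has a $5$-CDC with a member $F\supseteq C^*$. Replace $F$ by $C$ and $F\sd C$. These two cycles cover the edges of $F$ once and the edges of $A$ twice.
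\end{proof}

\subsection*{Non-separating cycles}

Call two components of a cycle $C$ \emph{weakly joined} if they are separated by an edge-cut of size at most three which contains no edge of $C$. By Menger's theorem, this fails exactly when four edge-disjoint paths join them in $G/C$.

\begin{lemma}\label{l:merge}
Let $C$ be a non-separating cycle of a bridgeless cubic graph $G$, with components $C_1,\dots,C_k$, where $k\in\{2,3\}$. If no two of them are weakly joined, then some circuit of $G$ contains $V(C)$.
\end{lemma}

\begin{proof}
The vertices of $C$ are leaves of the connected graph $H=G-E(C)$, so $H-V(C)$ is connected and non-empty. Let $u_i$ be the vertex of $G/C$ which represents $C_i$. No $u_i$ is a cut vertex, and a cut vertex of degree three would give a bridge. So $G/C$ is $2$-connected and has a circuit $Z$ through $u_1$ and $u_2$.

If $k=2$, then $Z$ gives two disjoint paths of $H$ from $C_1$ to $C_2$. Extend them to a partition of $V(H)$ into two sets which are connected in $H$. Each $C_i$ has an edge between the two sets. Delete one such edge from each $C_i$, and join the two ends in each set by a path of $H$ inside that set. This gives the required circuit.

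Let $k=3$. We first show that $Z$ can be chosen through $u_3$ as well. Suppose that $u_3\notin V(Z)$, and take two internally disjoint paths from $u_3$ to distinct vertices of $Z$. If their ends lie on a common $u_1$--$u_2$ path of $Z$, we reroute $Z$ through them. Otherwise their ends are interior vertices of different $u_1$--$u_2$ paths. Since $C_3$ and $C_1$ are not weakly joined, one augmentation step gives three edge-disjoint paths from $u_3$ to $V(Z)$, two of which keep these ends. As all vertices other than the $u_i$ have degree three, the paths are internally disjoint and the third end is new. Two of the three ends lie on a common $u_1$--$u_2$ path, and again we reroute.

Thus $H$ has three disjoint paths, one between each pair of circuits. Extend them to a partition $V_1,V_2,V_3$ of $V(H)$ into sets connected in $H$, such that $C_i$ meets $V_j$ whenever $i\ne j$. An edge of $C$ has \emph{type $i$} if it joins the two sets other than $V_i$. Each $C_i$ has an edge of type $i$, or else it has edges of both other types. If we can choose one edge from each circuit with three distinct types, we delete them and join their ends inside each $V_i$ as before.

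Otherwise Hall's theorem shows that some type does not occur at all, say type $1$. Then $C_2$ has an edge of type $2$ and $C_3$ has an edge of type $3$. Denote the latter by $y_2w_2$ and the former by $y_3w_3$, where $y_j\in V_1$ and $w_j\in V_j$. Orient $C_1$. For $j=2,3$ take a maximal subpath $R_j$ of $C_1$ inside $V_j$. Its predecessor $x_j^-$ and its successor $x_j^+$ lie in $V_1$.

Choose signs $\varepsilon_2,\varepsilon_3$. For $j=2,3$ delete from $C$ the edge $y_jw_j$ and the edge between $R_j$ and $x_j^{\varepsilon_j}$, and join the two ends in $V_j$ by a path in $H[V_j]$. Provided that $x_2^{\varepsilon_2}\ne x_3^{\varepsilon_3}$, we obtain two disjoint paths covering $V(C)$. If the signs are equal, these paths join $y_2$ to $x_3^{\varepsilon_3}$ and $y_3$ to $x_2^{\varepsilon_2}$. If the signs differ, they join $y_2$ to $y_3$ and $x_2^{\varepsilon_2}$ to $x_3^{\varepsilon_3}$. Two disjoint paths of $H[V_1]$ which pair the four ends in any other way complete a circuit.

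Fix a spanning tree of $H[V_1]$, and number the vertices of its $y_2$--$y_3$ path in order from $y_2$. For a leaf $x\neq y_2,y_3$ let $\pi(x)$ be the number of the nearest vertex on this path. If $\pi(x)<\pi(x')$, the tree contains disjoint $y_2$--$x$ and $x'$--$y_3$ paths. If $\pi(x)=\pi(x')$ and $x\neq x'$, it contains disjoint $y_2$--$y_3$ and $x$--$x'$ paths, because degrees are at most three. Hence equal signs succeed unless $\pi(x_3^{\varepsilon_3})<\pi(x_2^{\varepsilon_2})$, and different signs succeed unless $\pi(x_2^{\varepsilon_2})=\pi(x_3^{\varepsilon_3})$. If all four choices failed, then
\[
\pi(x_3^+)<\pi(x_2^+)=\pi(x_3^-)<\pi(x_2^-)=\pi(x_3^+),
\]
which is absurd.
\end{proof}

\begin{thm}\label{t:nonsep}
Let $C$ be a non-separating cycle of a bridgeless graph $G$. Suppose that $C$ has at most three components or, more generally, that among any four of its components two are weakly joined. Then $C$ is a member of a $6$-CDC of $G$.
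\end{thm}

\begin{proof}
By expansion we may assume that $G$ is cubic. We use induction on $|V(G)|$. If no two components of $C$ are weakly joined, then there are at most three. The result then follows from Theorem \ref{t:strong} if $C$ is empty, and from Corollary \ref{c:span} and Lemma \ref{l:merge} otherwise.

So let two components be separated by a cut of size at most three avoiding $C$. Split $G$ along it into $G_1$ and $G_2$. The part $C^i$ of $C$ in $G_i$ is non-separating. Among four edge-disjoint paths between two components in $G_i/C^i$, at most one passes through the contracted side, and that side is connected. Such paths therefore lift to $G/C$, so $C^i$ inherits the hypothesis. By induction, $G_i$ has a $6$-CDC whose sixth member is $C^i$. The sixth colour does not appear on the cut, so the two covers combine to a $6$-CDC of $G$ with sixth member $C$.
\end{proof}

\section{Corollaries for cubic graphs}\label{s:cor}

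\begin{cor}
Let $C$ be a non-separating cycle of a bridgeless cubic graph $G$. If at most three circuits of $C$ have length four or more, then $C$ is a member of a $6$-CDC of $G$.
\end{cor}

\begin{proof}
A circuit of $C$ of length at most three is weakly joined to every other one. Apply Theorem \ref{t:nonsep}.
\end{proof}

In \cite[Section 4]{HZZ} the next statement is obtained when the circuits and single edges number at most three in total.

\begin{cor}
Suppose that a bridgeless cubic graph $G$ decomposes into a spanning tree, at most three circuits and any number of single edges. Then the union of the circuits is a member of a $6$-CDC of $G$.
\end{cor}

\begin{proof}
The union avoids the edges of a spanning tree, so it is non-separating.
\end{proof}

\section{Remarks and open problems}\label{s:open}

The numbers five and six are best possible. The Petersen graph has no $4$-CDC, so five cycles are needed in Theorem \ref{t:strong}. Now expand one of its vertices to a triangle $C$, which is a non-separating circuit. If $C$ were a member of a $5$-CDC, the other four members would give a $4$-CDC of the Petersen graph. So six cycles are needed in Corollary \ref{c:span} and Theorem \ref{t:nonsep}, already for a single circuit. In particular, the five-cycle conclusions of \cite{HZZ} do not survive the removal of the tree hypothesis.

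By the proof of Theorem \ref{t:nonsep}, a smallest counterexample to Conjecture \ref{con:nonsep} has at least four prescribed circuits, any two of which are joined by four edge-disjoint paths in $G/C$. Our argument does not reach this case. Proposition \ref{p:grow} provides a flow once all prescribed circuits are identified to a single vertex, but it does not control the net flow into each of them. Corollary \ref{c:span} avoids this difficulty by merging the circuits first, which suggests the following question. A positive answer would prove Conjecture \ref{con:nonsep}, with six cycles.

\begin{problem}
Does Lemma \ref{l:merge} hold for all $k\geq4$?
\end{problem}

\end{document}
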